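\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{definition}{\bf Definition}[section]
\newtheorem{proposition}{\bf Proposition}[section]
\newtheorem{remark}{\bf Remark}[section]

\def\Proof{\noindent{\it Proof.}\quad}
\def\End{\hfill$\Box$\vskip 4mm}
\def\eps{\varepsilon}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}

\begin{document}

\title{On a Transonic Free Boundary Problem and Detached Shocks past a Given Blunt Body for the Full Euler System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a uniform supersonic stream of a polytropic gas which meets a given symmetric convex blunt body in the plane, the body being a wedge outside a bounded set. The shock in front of the body is a free boundary for the steady full Euler system, and the flow behind it is rotational and has a stagnation point. We look for global solutions which are uniformly subsonic behind the shock and do not stagnate at infinity. For every incoming Mach number greater than one, we prove that such a solution exists if and only if the half-angle of the wedge does not exceed the detachment angle. In that case every sufficiently large stand-off distance is attained by a smooth shock of positive curvature. This solves the full Euler problem left open by Bae and Xiang, who treated potential flows at large Mach numbers. The proof uses potential-stream coordinates in which a potential of the momentum flux replaces the velocity potential.
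\\[6pt]
{\sl Keywords:} Free boundary, Detached shock, Full Euler system, Stagnation point.
\\
{\sl 2020 MR Subject Classification:} 35R35 35Q31 76H05 76L05 30C62
\end{abstract}

\section{Introduction}

The subject of this paper is the shock which stands in front of a blunt body in a supersonic stream. A shock can turn a given stream by at most a certain angle $\theta_d<\pi/2$, the detachment angle, so it cannot be attached to a blunt nose (\cite{CF}). Detached shocks were studied in the hodograph plane as early as 1945 by F. I. Frankl \cite{Frankl}, but the rigorous theory of flows past bodies deals mostly with attached shocks. In particular, the transonic shocks past wedges obtained for the full Euler system in \cite{CCF1,CCF2} are small perturbations of straight ones. We refer to \cite{ChenF} for a survey.

The existence theorems for detached shocks known to us are for potential flows. J. Chen, C. Christoforou and K. Jegdi\'c \cite{CCJ} obtained a family of detached shocks in a bounded domain in front of a sharp wedge. The work closest to ours is that of M. Bae and W. Xiang \cite{BX1}. For a symmetric convex body obtained by rounding the tip of a wedge, they constructed a global potential flow with a convex detached shock and with the strong oblique shock as its far field, provided that the incoming Mach number is sufficiently large. In \cite{BX2} they singled out the corresponding problem for the full Euler system as open. Very recently, V. W. Elling \cite{Elling} studied irrotational bow shocks which are of weak type at infinity, and constructed examples in the velocity plane, including some with Mach number close to one. A curved shock of finite strength produces entropy and vorticity, which the potential model neglects. Here we solve the problem for the full Euler system, for all the bodies of \cite{BX1} with half-angle at most $\theta_d$, and with no restriction on the Mach number.

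The density $\rho$, the velocity ${\bf u}=(u,v)$ and the pressure $p$ of a steady polytropic flow with adiabatic exponent $\gamma>1$ obey
\begin{align}
\label{euler}
{\rm div}(\rho{\bf u})=0,\quad
{\rm div}(\rho{\bf u}\otimes{\bf u})+\nabla p=0,\quad
{\rm div}(\rho{\bf u}B)=0,\qquad
B=\frac{|{\bf u}|^2}{2}+\frac{c^2}{\gamma-1},
\end{align}
where $c=\sqrt{\gamma p/\rho}$. We write $z=x+iy$, $u+iv=qe^{i\theta}$, $M=q/c$ and $U=(\rho,{\bf u},p)$, and we call $S=p/\rho^\gamma$ the entropy. The incoming state $(\rho_\infty,(u_\infty,0),p_\infty)$ is constant, with $u_\infty>0$ and $M_\infty>1$. The body is $W=\{x\ge X_w(y)\}$, where, for some $\theta_w\in(0,\pi/2)$,
\begin{align}
\label{body}
X_w\in C^2(\mathbb R)\mbox{ is even and convex},\quad X_w(0)=0,\quad
X_w'(y)=\cot\theta_w\mbox{ for large }y.
\end{align}
The unknowns are a shock $\Gamma_{\rm sh}=\{x=X_s(y)\}$ with $X_s<X_w$ and a flow in $\Omega=\{X_s(y)<x<X_w(y)\}$ such that
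\begin{align}
\label{phy1}
&\mbox{the system \eqref{euler} holds}&&\mbox{in }\Omega,
\\
\label{phy2}
&[\rho{\bf u}\cdot\nu]=0,\quad[\rho({\bf u}\cdot\nu){\bf u}+p\nu]=0,\quad[B]=0,\quad p>p_\infty&&\mbox{on }\Gamma_{\rm sh},
\\
\label{phy3}
&{\bf u}\cdot\nu=0&&\mbox{on }\partial W.
\end{align}
Here $\nu$ is the normal and $[\,\cdot\,]$ is the jump from the incoming state. The number $d=-X_s(0)$ is the stand-off distance.

Our starting point is the method of C. Wang and Z. Xin \cite{WX} for subsonic potential jets. Their domain is bounded by streamlines and by level sets of the velocity potential. In potential-stream coordinates its shape is therefore known, although part of its boundary is free. They solve a fixed boundary problem there, prove continuous dependence, and then adjust the remaining data to meet the prescribed geometry. Our flow has no velocity potential. However, conservation of momentum provides a potential $\varphi$, and the Rankine--Hugoniot conditions make the shock a level set of it. With the stream function $\psi$, it maps the upper half of $\Omega$ onto a quadrant, the shock playing the part of the inlet in \cite{WX}. For a given entropy field and a given pressure on the nose, finding the flow then amounts to mapping a known domain of the $(p,\theta)$-plane onto the quadrant by a solution of a linear elliptic system. No background solution is needed.

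Three difficulties remain which have no counterpart in \cite{WX}. The first is that the entropy is transported from the unknown shock. The mapping formulation makes it a monotone function of $\psi$ with values in a fixed interval, and this yields both compactness and subsonicity. The second is that the system degenerates at the stagnation point, at a rate which depends on the entropy. We cut off the pressure slightly below its stagnation value $p_0$ and prove the estimate $\psi\le C\sqrt{p_0-p}$, which restores uniform ellipticity in the variable $-\log(p_0-p)$. The third is that the body is prescribed, while the pressure on it is unknown. We determine this pressure by penalizing the support function of the wall, and prove that the resulting walls converge to the given one.

Several classical ideas enter the proof. Potentials of the momentum flux were used by C. Loewner \cite{Loewner}, the variables $(p,\theta)$ for rotational flows by L. I. Sedov \cite{Sedov}, and quasiconformal mappings for subsonic flows by L. Bers \cite{Bers}. Replacing a stagnation point by a small region of constant pressure goes back to Chaplygin. That a convex profile acts as an obstacle for a Legendre transform in the hodograph plane is due to H. Brezis and G. Stampacchia \cite{BS}, for potential flows without shocks.

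The theorems are stated in $\S\,2$, where the coordinates are also introduced. The fixed boundary problem is treated in $\S\,3$, and the free boundary problem in $\S\,4$.

\section{Main results and formulation in potential-stream coordinates}

We begin with the class of solutions and the theorems. After recalling the shock polar, we derive the equations used in the construction.

\subsection{Main results}

\begin{definition}
\label{def}
A pair $(U,\Gamma_{\rm sh})$ is called a solution to the problem \eqref{phy1}--\eqref{phy3} if $X_s\in C^1(\mathbb R)$, $X_s<X_w$, $U\in C^1(\Omega)\cap C(\overline\Omega)$ is bounded, \eqref{phy1}--\eqref{phy3} hold, and
$$
p>0,\qquad\inf_\Omega\rho>0,\qquad\sup_\Omega M<1,\qquad\liminf_{|z|\to\infty}q>0.
$$
\end{definition}

\begin{theorem}
\label{main1}
Let $\gamma>1$ and $M_\infty>1$, and let $W$ satisfy \eqref{body}. If $\theta_w\le\theta_d$, there is a constant $d_*>0$, depending only on $\gamma$, the incoming state and $W$, such that for every $d\ge d_*$ the problem \eqref{phy1}--\eqref{phy3} has a solution with stand-off distance $d$. If $\theta_w>\theta_d$, the problem has no solution.
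\end{theorem}

When $\theta_w\le\theta_d$, the subscript $e$ refers to the state behind the strong oblique shock $x=t_ey$ with deflection $\theta_w$. The subscript $n$ refers to the state behind the normal shock, and $p_0$ is the stagnation pressure of the latter state.

\begin{theorem}
\label{main2}
The solutions in Theorem \ref{main1} can be chosen symmetric about the $x$-axis and with the following properties.

{\rm(i)} $X_s\in C^\infty(\mathbb R)$, $X_s''>0$, and $X_s'(y)\to\pm t_e$ as $y\to\pm\infty$.

{\rm(ii)} $U\in C^\infty(\Omega\cup\Gamma_{\rm sh})$, $U$ is locally H\"older continuous in $\overline\Omega$, and
$$
B=B_\infty,\quad p_e<p<p_0,\quad S_e<S<S_n,\quad 0<\theta<\pi/2\qquad\mbox{in }\Omega\cap\{y>0\}.
$$

{\rm(iii)} $(p,\theta)$ is one-to-one in $\Omega$, and $(p,|\theta|)\to(p_e,\theta_w)$ as $|z|\to\infty$.

{\rm(iv)} The origin is the only stagnation point in $\overline\Omega$, and the vorticity does not vanish in $\Omega\setminus\{y=0\}$.
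\end{theorem}

\begin{remark}
For such solutions a lower bound on $d$ is necessary (Proposition \ref{smalld}). We do not determine the least admissible $d$, and we do not prove uniqueness for a given $d$. Flows which become supersonic again behind the shock are outside Definition \ref{def} and are not excluded by Theorem \ref{main1}.
\end{remark}

\subsection{The shock polar and the range of the states}

At a point where $X_s'=t$, the conditions \eqref{phy2} mean that $j=M_\infty^2/(1+t^2)>1$, $B=B_\infty$, and $(p,\theta,S)=(P(t),\Theta(t),{\mathcal S}(t))$, where
\begin{gather*}
P=p_\infty\frac{2\gamma j-\gamma+1}{\gamma+1},\qquad
\Theta=\arctan(Rt)-\arctan t,\\
{\mathcal S}=\frac{P}{(\rho_\infty R)^\gamma},\qquad
R=\frac{(\gamma+1)j}{(\gamma-1)j+2}.
\end{gather*}
We use the following standard facts (\cite[Chapter IV]{CF}). The functions $P$ and $\mathcal S$ are even, with negative derivatives for $t>0$. The function $\Theta$ is odd, $\Theta'(0)>0$, and $\Theta$ increases strictly on an interval $[0,t_d]$ to $\theta_d=\max|\Theta|$. The downstream state is subsonic for $|t|\le t_d$.

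Up to the end of $\S\,4.4$ we assume $\theta_w\le\theta_d$. Then $t_e\in(0,t_d]$ is defined by $\Theta(t_e)=\theta_w$, and
$$
p_e=P(t_e)<p_n=P(0),\qquad S_e={\mathcal S}(t_e)<S_n={\mathcal S}(0).
$$
Using $B=B_\infty$, we regard
\begin{gather*}
\rho=(p/S)^{1/\gamma},\qquad q^2=2B_\infty-\frac{2\gamma}{\gamma-1}S^{1/\gamma}p^{1-1/\gamma},\\
b=-q_p=\frac1{\rho q},\qquad a=b_p=\frac{1-M^2}{\rho^2q^3}
\end{gather*}
as functions of $(p,S)$. The number $p_0>p_n$ is given by $q(p_0,S_n)=0$. Both partial derivatives of $q^2$ are negative, and those of $c^2$ are positive. Hence, on $[p_e,p_0)\times[S_e,S_n]$,
\begin{align}
\label{range}
M\le M_e<1,\qquad q^2\asymp(p_0-p)+(S_n-S),\qquad b\asymp q^{-1},\qquad a\asymp q^{-3}.
\end{align}
Here $\asymp$ means that the ratio lies between $C^{-1}$ and $C$. Unless indicated otherwise, constants $C$ depend only on $\gamma$, the incoming state and $W$.

\subsection{Formulation in potential-stream coordinates}

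Conservation of mass and momentum states that the forms
\begin{align}
\label{forms}
d\psi=\rho u\,dy-\rho v\,dx,\qquad
\varpi=(qe^{i\theta}-u_\infty)\,d\psi-i(p-p_\infty)\,dz
\end{align}
are closed. Put $m=\rho_\infty u_\infty$. The first two conditions in \eqref{phy2} state that
\begin{align}
\label{rh}
d\psi=m\,dy,\qquad\varpi=0\qquad\mbox{along }\Gamma_{\rm sh}.
\end{align}
Define the potential $\varphi$ by $d\varphi=\re((1+i)\varpi)$. With $\omega=\cos\theta\,dx+\sin\theta\,dy$, one has
\begin{align}
\label{dz}
dz=e^{i\theta}(\omega+ib\,d\psi),\qquad d\varphi=k\omega-l\,d\psi,
\end{align}
where
$$
k=(p-p_\infty)(\cos\theta+\sin\theta),\qquad
l=u_\infty+\big((p-p_\infty)b+q\big)(\sin\theta-\cos\theta).
$$
In the range \eqref{range}, and for $0\le\theta\le\pi/2$, we have $k\asymp1$ and $|l|\le C/q$. Thus $\varphi$ increases along the streamlines and is constant on the shock, and the upper half of the flow should correspond to
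$$
Q=\{\zeta=\varphi+i\psi:\varphi>0,\ \psi>0\}.
$$

Let $\partial_s$ and $\partial_\perp$ be the derivatives in the directions $e^{i\theta}$ and $ie^{i\theta}$. Where $q>0$, a $C^1$ solution to \eqref{euler} satisfies
\begin{align}
\label{intrinsic}
\rho q^2\,\partial_\perp\theta=(1-M^2)\,\partial_sp,\qquad
\rho q^2\,\partial_s\theta=-\partial_\perp p.
\end{align}
By \eqref{dz}, $\partial_s=k\partial_\varphi$ and $b\partial_\perp=\partial_\psi-l\partial_\varphi$. So \eqref{intrinsic} is equivalent to
\begin{align}
\label{chap}
\theta_\psi-l\theta_\varphi=ka\,p_\varphi,\qquad p_\psi-lp_\varphi=-kq\,\theta_\varphi.
\end{align}
These equations take the place of the Chaplygin equations in \cite{WX}. Put $w=p+i\theta$. If $w=g(\zeta)$ is invertible, then \eqref{chap} is equivalent to the following system for $f=g^{-1}=\varphi+i\psi$:
\begin{align}
\label{hod}
\varphi_p=ka\,\psi_\theta-l\psi_p,\qquad\varphi_\theta=-kq\,\psi_p-l\psi_\theta.
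\end{align}
This system is linear once $S$ is given as a function of $w$. We shall solve \eqref{hod} and recover the flow from its solution.

\section{The fixed boundary problem}

Throughout this section the entropy and the pressure on the nose are given. Let $\eps>0$ be small, $J=[\theta_w,\pi/2]$, ${\mathcal R}=(p_e,p_0)\times(0,\pi/2)$, and
$$
{\mathscr C}_\eps=\big\{(S,\beta)\in L^2({\mathcal R})\times C(J):
S_e\le S\le S_n,\ p_n\le\beta\le p_0-\eps-\eps^3\big\}.
$$
Here $\beta(\theta)$ stands for the pressure at the point of the nose with inclination $\theta$. Set
\begin{gather*}
D_0=\{p+i\Theta(t):0<t<t_e,\ P(t)<p<p_0\},\\
D=\big(D_0\cup\{\theta_w\le\theta<\pi/2,\ p>\beta(\theta)\}\big)\cap\{p<p_0-\eps\},
\end{gather*}
and denote by $N=p_n$, $A=p_0-\eps$ and $E=p_e+i\theta_w$ three points of $\partial D$. The set $D$ is a Jordan domain. In the positive order, its boundary consists of the segment $NA$, a segment on $p=p_0-\eps$, a segment on $\theta=\pi/2$, the graph of $\beta$, a segment on $\theta=\theta_w$ ending at $E$, and the arc
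$$
\Pi=\{P(t)+i\Theta(t):0\le t\le t_e\}
$$
of the shock polar. The fixed boundary problem is to find a homeomorphism $f:\overline D\to\overline Q\cup\{\infty\}$ of class $W^{1,2}_{\rm loc}(D)$ which solves \eqref{hod} and satisfies
\begin{align}
\label{norm}
f(N)=0,\qquad f(E)=\infty,\qquad\int_0^{f(A)}\frac{d\varphi}{\re g(\varphi)-p_\infty}=1,
\end{align}
where $g=f^{-1}$. Such a map preserves orientation, so it sends $\Pi$ to the imaginary axis and the rest of $\partial D$ to the real axis. The last condition in \eqref{norm} will make the stand-off distance equal to one.

\subsection{Well-posedness and continuous dependence}

We need the following facts on quasiconformal mappings.

\smallskip
(Q1) If $\mu_1,\mu_2$ are measurable and $|\mu_1|+|\mu_2|\le\kappa<1$ in $\mathbb C$, then
\begin{align}
\label{belt}
f_{\bar w}=\mu_1f_w+\mu_2\overline{f_w}
\end{align}
has exactly one homeomorphic solution in $W^{1,2}_{\rm loc}(\mathbb C)$ which fixes $0$ and $1$ (\cite[$\S\S\,6.2,\,8.2$]{AIM}).

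\smallskip
(Q2) A sequence of $K$-quasiconformal embeddings of a domain into the sphere, which either fix three given points or omit a given open set, has a locally uniformly convergent subsequence. The limit is a $K$-quasiconformal embedding or, in the second case only, possibly a constant. If it is an embedding, the inverses converge uniformly on compact subsets of its image. Uniformly bounded $K$-quasiconformal maps are locally uniformly bounded in $W^{1,2}$ and in $C^{1/K}$ (\cite[Chapter II]{LV}, \cite[Chapter 3]{AIM}).

\smallskip
We also use that quasiconformal maps can be reflected in segments, and that composition with them preserves $W^{1,2}_{\rm loc}$ and obeys the chain rule.

\begin{proposition}
\label{fixed}
For each $(S,\beta)\in{\mathscr C}_\eps$, the problem \eqref{hod}, \eqref{norm} has a unique solution $f$. It is quasiconformal, and for each $p_1<p_0$ its distortion in $\{p\le p_1\}$ is bounded independently of $\eps$, $S$ and $\beta$. For fixed $\eps$, the map $(S,\beta)\mapsto g$ is continuous from ${\mathscr C}_\eps$ to $C(\overline Q\cup\{\infty\})$.
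\end{proposition}

\Proof
At each point, the matrices $Df$ which satisfy \eqref{hod} form a real two-dimensional space parametrized by $\nabla\psi$, and on this space
$$
\det Df=k(q\psi_p^2+a\psi_\theta^2).
$$
By \eqref{range}, these matrices satisfy $|f_{\bar w}|\le\kappa(p_1)|f_w|$ with $\kappa(p_1)<1$ if $p\le p_1$. Hence \eqref{hod} is equivalent to an equation \eqref{belt} whose coefficients are continuous functions of $(p,\theta,S)$, with $|\mu_1|+|\mu_2|\le\kappa(p_1)$ for $p\le p_1$.

Let $\Lambda:Q\to D$ be the conformal map sending $0,1,\infty$ to $N,A,E$. The equation for $f\circ\Lambda$ is again of the form \eqref{belt}, with the same bound. Extend its coefficients to $\mathbb C$ by $\mu_j(\bar\zeta)=\overline{\mu_j(\zeta)}$ and $\mu_j(-\zeta)=\mu_j(\zeta)$, and let $\chi$ be the solution given by (Q1). Real multiples of solutions are solutions. So uniqueness gives first $\chi(\bar\zeta)=\overline{\chi(\zeta)}$, and then $\chi(-\zeta)=\chi(-1)\chi(\zeta)$, which forces $\chi(-1)=-1$. Thus $\chi$ preserves both axes and maps $Q$ onto itself. The map $f=\lambda\chi\circ\Lambda^{-1}$ satisfies \eqref{norm} precisely when
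\begin{align}
\label{lambda}
\lambda^{-1}=\int_0^1\big(\re\Lambda(\chi^{-1}(s))-p_\infty\big)^{-1}ds.
\end{align}
Conversely, for any solution $f$, reflection extends $f\circ\Lambda$ to a homeomorphic solution in $\mathbb C$, which must be $f(A)\chi$.

Let $(S_j,\beta_j)\to(S,\beta)$. The boundaries of the domains converge uniformly as parametrized curves, so $\Lambda_j\to\Lambda$ uniformly by Rad\'o's theorem (\cite[Theorem 2.11]{Pom}). Hence $S_j\circ\Lambda_j\to S\circ\Lambda$ in $L^2_{\rm loc}(Q)$, and the coefficients of the equations for $\chi_j$ converge locally in measure. By (Q2), every subsequence of $\chi_j$ has a further subsequence converging uniformly on the sphere and weakly in $W^{1,2}_{\rm loc}$. Its limit is $\chi$ by (Q1). Together with \eqref{lambda}, this gives $g_j\to g$ uniformly.
\End

\subsection{Uniform estimates}

Define the increasing homeomorphism $t:[0,\infty)\to[0,t_e)$ and the function $\Sigma$ by
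\begin{align}
\label{tsigma}
g(i\psi)=P(t(\psi))+i\Theta(t(\psi)),\qquad\Sigma(\psi)={\mathcal S}(t(\psi)).
\end{align}

\begin{lemma}
\label{uniform}
The following hold uniformly for small $\eps$ and $(S,\beta)\in{\mathscr C}_\eps$.

{\rm(i)} $g(\zeta)\to E$ as $\zeta\to\infty$. In particular, $|f|\le C$ on $\overline D\cap\{p\ge p_n\}$.

{\rm(ii)} Each point $i\psi$ with $\psi\ge0$ has a fixed neighborhood in $\overline Q$ on which $\re g\le(p_n+p_0)/2$ and $g$ has bounded H\"older norm.

{\rm(iii)} For each $p'\in(p_n,p_0)$, $f(A)-f(p')\ge1/C(p')$ if $\eps<(p_0-p')/2$.
\end{lemma}

\Proof
Fix $p_1\in(p_n,p_0)$, let $\eps<p_0-p_1$, and put $D_1=D_0\cap\{p<p_1\}$. This subdomain of $D$ does not depend on $\eps$ or $\beta$. Fix a conformal map $\Lambda_1:Q\to D_1$ sending $0,\infty$ to $N,E$. The arc of $\partial D_1$ from $p_1$ through $p_1+i\theta_w$ to $p_n+i\theta_w$ corresponds to a compact interval $I\subset(0,\infty)$, and the rest of $\partial D_1$ lies on $\partial D$. By reflection in both axes, $\chi=f\circ\Lambda_1$ therefore extends to a $K(p_1)$-quasiconformal embedding of the complement of $I\cup(-I)$ in the sphere. It fixes $0$ and $\infty$ and maps the imaginary axis onto itself.

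The maps $\chi/|\chi(i)|$ fix $0,i,\infty$. By (Q2), their images contain fixed neighborhoods of $0$ and $\infty$. Since $\chi$ omits $f(A)$, the numbers $|\chi(i)|$ and $f(A)$ are comparable. By \eqref{norm}, $p_n-p_\infty\le f(A)\le p_0-p_\infty$. Hence the maps $\chi$ themselves form a precompact family, all of whose limits are embeddings.

It follows that the maps $\chi^{-1}$ are defined and equicontinuous on a fixed neighborhood of the compactified imaginary axis, and uniformly H\"older continuous near each of its finite points. The map $\Lambda_1$ is continuous at $\infty$. It is H\"older continuous near the finite points of that axis, since $\Pi$ is smooth and meets $NA$ at a right angle. As $g=\Lambda_1\circ\chi^{-1}$ there, the choice $p_1=(p_n+p_0)/2$ gives (i) and (ii).

For (iii), take $p_1=(p'+p_0)/2$ and fix $p''\in(p',p_1)$. Then $f(A)-f(p')\ge f(p'')-f(p')$, which is bounded below because the limits of $\chi$ are injective.
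\End

\section{The free boundary problem}

The problem \eqref{phy1}--\eqref{phy3} is invariant under dilations. We therefore put $\sigma=1/d$ and look for a flow past $\sigma W$ with stand-off distance one. The body enters through its support function
$$
h_W(\theta)=\max_{z\in W}\im(e^{-i\theta}z),\qquad\theta\in J.
$$
By \eqref{body}, the maximum is attained in a fixed bounded set, and the curvature of $\partial W$ is at most $1/r_0$ for some $r_0>0$. The measure $h_W''+h_W$ is the arc length of $\partial W$ expressed through the inclination. Hence
\begin{align}
\label{hW}
h_W\ge0\mbox{ is Lipschitz},\qquad h_W(\pi/2)=0,\qquad h_W''+h_W\ge r_0\ \mbox{ in }(\theta_w,\pi/2),
\end{align}
the last inequality in the sense of distributions.

\subsection{Approximate solutions}

For a solution $f$ to the fixed boundary problem, extend $\psi$ by zero outside $\overline D$ and define functions of $w$ by
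$$
G=\int_0^{\psi(w)}q(p,\Sigma(s))\,ds,\qquad
V=\int_0^{\psi(w)}b(p,\Sigma(s))\,ds,\qquad
F=\int_0^{\psi(w)}a(p,\Sigma(s))\,ds.
$$
Set
$$
H(\theta)=\int_{p_n}^{p_0-\eps}F(p+i\theta)\,dp,\qquad\theta\in J.
$$
We shall see in \eqref{HH} that $H$ is nearly the support function of the wall.

\begin{proposition}
\label{schauder}
For each $\sigma>0$ and each small $\eps$, there is $(S,\beta)\in{\mathscr C}_\eps$ such that $S=\Sigma(\psi)$ and, on $J$,
\begin{align}
\label{penalty}
H\le\sigma h_W+C\eps,\qquad\beta>p_n\mbox{ if and only if }H>\sigma h_W.
\end{align}
\end{proposition}

\Proof
Define a map of the closed convex set ${\mathscr C}_\eps$ into itself by
$$
{\mathscr T}(S,\beta)=\Big(\Sigma(\psi),\ \min\big\{p_n+\eps^{-1}(H-\sigma h_W)^+,\ p_0-\eps-\eps^3\big\}\Big).
$$
By Lemma \ref{uniform} (i) and (ii), the functions $\Sigma$ are equicontinuous on $[0,\infty]$. Outside any neighborhood of $E$ the maps $f$ are uniformly bounded, so their Dirichlet integrals there are bounded, with a bound depending on $\eps$. Thus the extended functions $\psi$ are continuous in $\mathbb C\setminus\Pi$ and bounded in $W^{1,2}_{\rm loc}(\mathbb C\setminus\Pi)$.

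On a closed disc which misses $\Pi$, $\psi$ attains both extrema on the boundary. Indeed, $f$ is an open map in $D$, and the complement of $D$ is connected and unbounded. By the Courant--Lebesgue lemma, the functions $\psi$ are locally equicontinuous in $\mathbb C\setminus\Pi$. Since $[p_n,p_0]\times J$ misses $\Pi$, the range of $\mathscr T$ is precompact.

If $(S_j,\beta_j)\to(S,\beta)$, Proposition \ref{fixed} gives $\Sigma_j\to\Sigma$ uniformly and $\psi_j\to\psi$ pointwise off $\partial D$. By equicontinuity, the latter convergence is locally uniform off $\Pi$. So $\mathscr T$ is continuous, and it has a fixed point by Schauder's theorem.

The second assertion in \eqref{penalty} is immediate, and so is the first where $\beta<p_0-\eps-\eps^3$. At the other points, \eqref{range} and Lemma \ref{uniform} (i) give $H\le C\eps^3\eps^{-3/2}\le C\eps$.
\End

From now on $f$ corresponds to such a fixed point.

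\begin{proposition}
\label{flow}
There is a $C^1$ diffeomorphism $z(\zeta)$ of $\overline Q$ onto a closed region $\overline{\Omega_\eps^+}$, with $z(0)=-1$, which carries $(p,\theta,S)$ to a continuous weak solution to \eqref{euler}. The pair $(p,\theta)$ has square integrable gradient and satisfies \eqref{intrinsic} almost everywhere. Moreover:

{\rm(i)} The imaginary half-axis is mapped onto a curve $x=X_s(y)$, $y\ge0$, on which $\psi=my$, $X_s'(y)=t(my)$, and \eqref{phy2} holds.

{\rm(ii)} The real half-axis is mapped onto a curve of inclination $\theta$, called the wall, along which $x$ and $y$ are nondecreasing. It consists of the segment $[-1,0]$, an arc $\Gamma_\eps^0$ on which $p=p_0-\eps$, and an unbounded convex curve $\Gamma_\eps$ whose inclination decreases from $\pi/2$ to $\theta_w$.
\end{proposition}

\Proof
In $D$ define
$$
\omega=a\psi_\theta\,dp-q\psi_p\,d\theta,\qquad\vartheta=e^{i\theta}(\omega+ib\,d\psi),
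$$
and define $\varpi$ by \eqref{forms} with $\vartheta$ in place of $dz$. Then \eqref{hod} reads $d\varphi=k\omega-l\,d\psi=\re((1+i)\varpi)$. Since $S=\Sigma(\psi)$, the chain rule gives
$$
dG=q\,d\psi-V\,dp,\qquad dV=b\,d\psi+F\,dp,\qquad F_\theta=a\psi_\theta.
$$
Hence
$$
\vartheta=e^{i\theta}\big((F_\theta-iF)\,dp-G_p\,d\theta\big)+d(ie^{i\theta}V),
$$
and, in the sense of distributions,
\begin{gather*}
d\vartheta=e^{i\theta}(G_{pp}+F_{\theta\theta}+F)\,d\theta\wedge dp,\\
d(qe^{i\theta}d\psi)=e^{i\theta}(iq\psi_p+b\psi_\theta)\,d\theta\wedge dp=i\,dp\wedge\vartheta.
\end{gather*}
The second identity yields $d\varpi=-i(p-p_\infty)\,d\vartheta$. Therefore
$$
0=d(d\varphi)=k(G_{pp}+F_{\theta\theta}+F)\,d\theta\wedge dp.
$$
As $k$ is a positive smooth function of $w$, both $\vartheta$ and $\varpi$ are closed. Written in terms of $\psi$, the last equation is
\begin{align}
\label{sedov}
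(q\psi_p)_p+(a\psi_\theta)_\theta-b\psi_p=0.
\end{align}

Let $dz=\vartheta$. As a function of $\zeta$, $z$ satisfies
\begin{align}
\label{zder}
z_\varphi=e^{i\theta}/k,\qquad z_\psi=e^{i\theta}(l/k+ib).
\end{align}
The right-hand sides are continuous on $\overline Q$. So $z\in C^1(\overline Q)$, its Jacobian is $b/k>0$, and we may take $z(0)=-1$. The relations \eqref{forms} and \eqref{dz} hold. This gives \eqref{euler} weakly, and \eqref{intrinsic} by way of \eqref{chap}. The gradient of $g$ is square integrable because $g$ is quasiconformal with bounded image.

By \eqref{tsigma}, the state at $i\psi$ is the state behind a shock of slope $t=t(\psi)$. By \eqref{rh}, the vector $(dx,dy)=(t,1)$ gives $d\varphi=0$ and $d\psi=m$ there. Thus $z_\psi=(t+i)/m$ on the imaginary axis, which proves (i). Assertion (ii) follows from \eqref{zder}, \eqref{norm} and the description of $\partial D$.

It remains to prove injectivity. Put $\xi=x+y$ and $\eta=y-x$. Then $\xi_\varphi=1/(p-p_\infty)\asymp1$, and $\xi(i\psi)$ increases to infinity. So $(\xi,\psi)$ maps $\overline Q$ diffeomorphically onto $\{\psi\ge0,\ \xi\ge\xi(i\psi)\}$. The sections of this set with constant $\xi$ are intervals, and $\eta$ increases strictly along them because the Jacobian of $z$ is positive. Hence $z$ is injective. Its image is the region between the wall and the shock, which are $1$-Lipschitz graphs over $\xi\ge-1$.
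\End

We reflect the flow in the $x$-axis, with $p,S$ even and $\theta,\psi$ odd, and call the resulting domain $\Omega_\eps$. Accordingly $t$ is extended as an odd function and $\Sigma$ as an even one. Since $\theta=0$ on $[-1,0]$, \eqref{intrinsic} holds in $\Omega_\eps$.

\subsection{Estimates near the shock and the stagnation point}

All bounds in this subsection are independent of $\eps$ and $\sigma$.

\begin{lemma}
\label{regular}
The flow is smooth in $\Omega_\eps$ and up to the shock. All derivatives of $X_s$, $t$ and $\Sigma$ are locally uniformly bounded, and so are those of $U$ in a fixed one-sided neighborhood of each bounded part of the shock. In particular,
\begin{align}
\label{quadratic}
0\le S_n-\Sigma(\psi)\le C\psi^2.
\end{align}
\end{lemma}

\Proof
By Lemma \ref{uniform} (ii) and \eqref{zder}, in a fixed one-sided neighborhood of a point of the shock the speed is bounded below, $p,\theta,S$ are bounded in $C^\alpha$, and $X_s$ is bounded in $C^{1,\alpha}$, for some $\alpha\in(0,1)$. After reflection this includes the vertex.

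The polar $t\mapsto(P(t),\Theta(t))$ is a regular curve, also at $t=0$. Choose smooth local coordinates $(T_1,T_2)$ in the $w$-plane such that $T_2=0$ and $T_1=t$ on it. The nonzero matrices $D(p,\theta)$ allowed by \eqref{intrinsic} are invertible, with determinant of one sign. So \eqref{intrinsic} can be written as $\nabla^\perp T_1=\pm{\bf A}\nabla T_2$, where ${\bf A}(p,\theta,S)$ is smooth and has positive definite symmetric part. Thus
\begin{align}
\label{T2}
{\rm div}({\bf A}\nabla T_2)=0,\qquad T_2=0\mbox{ on the shock}.
\end{align}

Suppose that $p,\theta,S\in C^{j,\alpha}$ and $X_s\in C^{j+1,\alpha}$ for some $j\ge0$. The Schauder theory (\cite[$\S\S\,8.11,\,6.4$]{GT}) gives $T_2\in C^{j+1,\alpha}$ in a smaller neighborhood, and then $T_1,p,\theta\in C^{j+1,\alpha}$. From $X_s'(y)=t(my)=T_1(X_s(y),y)$ we get $X_s\in C^{j+2,\alpha}$ and $\Sigma\in C^{j+1,\alpha}$. Since $\nabla\psi=(-\rho v,\rho u)\in C^{j,\alpha}$, also $S=\Sigma(\psi)\in C^{j+1,\alpha}$. Induction proves the assertions near the shock.

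Now that $\Sigma$ is smooth, the same induction applies in the interior with $(T_1,T_2)=(p,\theta)$. Finally, $|t(\psi)|\le C|\psi|$ and ${\mathcal S}'(0)=0$ give \eqref{quadratic}.
\End

Regard $z$ as a function on $\overline D\setminus\{E\}$, and introduce the Legendre-type function
$$
h=\im(e^{-i\theta}z)-V.
$$
From $dz=\vartheta$ and the formulas for $dG$ and $dV$,
\begin{align}
\label{legendre}
h_p=-F,\qquad h_\theta=-\re(e^{-i\theta}z),\qquad h_{\theta\theta}+h=G_p.
\end{align}
For $p_n<p<p_0-\eps$, let $L_p$ be the component of $D\cap\{\re w=p\}$ which starts on the segment $NA$. The curve $z(L_p)$ joins the segment $[-1,0]$ to $\Gamma_\eps$.

\begin{lemma}
\label{stagnation}
One has $q^2\asymp p_0-p$ in $D$. With $\tau=-\log(p_0-p)$, the map $\tau+i\theta$ is quasiconformal in $\Omega_\eps$ with uniformly bounded distortion. Furthermore, $|z|\le\delta_\eps:=C|\log\eps|^{-1/2}$ on $\Gamma_\eps^0$.
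\end{lemma}

\Proof
Since $z_\varphi$ is bounded in $Q$ and $z_\psi$ is bounded on the imaginary axis,
\begin{align}
\label{growth}
|z|\le C(1+|\zeta|).
\end{align}
By Lemma \ref{uniform} (i), $|z|\le C$ where $p\ge p_n$. Each point of $D$ with $p\ge p_n$ is joined, by a segment in $D$ on which $p$ is constant, to a boundary point where $\psi=V=0$. So \eqref{legendre} gives $|h|\le C$, and hence $V\le C$. On the other hand, \eqref{range} and \eqref{quadratic} give
$$
CV\ge\int_0^\psi\frac{ds}{\sqrt{p_0-p+s^2}}={\rm arsinh}\frac{\psi}{\sqrt{p_0-p}}.
$$
Therefore $\psi\le C\sqrt{p_0-p}$, and $q^2\asymp p_0-p$ follows from \eqref{range} and \eqref{quadratic}. For $p\le p_n$ this relation is obvious. The system \eqref{intrinsic} becomes
$$
\partial_\perp\theta=(1-M^2)\frac{p_0-p}{\rho q^2}\,\partial_s\tau,\qquad
\partial_s\theta=-\frac{p_0-p}{\rho q^2}\,\partial_\perp\tau,
$$
so the distortion is uniformly bounded.

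Consequently $|z_\theta|^2$ is at most $C$ times the Jacobian of $z$ with respect to $(\tau,\theta)$. For any Borel function $\varrho\ge0$, the Cauchy--Schwarz inequality yields
\begin{align}
\label{lengtharea}
\int_{p_n}^{p_0-\eps}\Big(\int_{z(L_p)}\varrho\,|dz|\Big)^2\frac{dp}{p_0-p}\le C\iint\varrho^2\,dx\,dy.
\end{align}
Take for $\varrho$ the indicator function of a fixed disc containing all the curves $z(L_p)$. Then one of them has length at most $\delta_\eps$. It starts on the negative real axis and ends in the closed first quadrant, so its end point has modulus at most $\delta_\eps$. The arc $\Gamma_\eps^0$ lies on the wall between the origin and this point, and $x,y$ are nondecreasing along the wall.
\End

\subsection{Recovery of the given body}

Put $Z(\theta)=z(\beta(\theta)+i\theta)$ for $\theta\in J$. The inclination of $\Gamma_\eps$ is at least $\theta$ before $Z(\theta)$ and at most $\theta$ after it. So the support function of $\Gamma_\eps$ is
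$$
\tilde H(\theta):=\max_{\Gamma_\eps}\im(e^{-i\theta}z)=\im(e^{-i\theta}Z(\theta))=h(\beta(\theta)+i\theta).
$$
By \eqref{legendre}, $\tilde H(\theta)-H(\theta)=h(p_0-\eps+i\theta)$. Lemma \ref{stagnation} therefore gives
\begin{align}
\label{HH}
|\tilde H-H|\le\delta_\eps\quad\mbox{on }J.
\end{align}
In view of \eqref{penalty}, any limit of $\Gamma_\eps$ lies in $\sigma W$. The next proposition shows that it cannot cut through the interior.

\begin{proposition}
\label{recovery}
There is $\sigma_*>0$ such that, for each fixed $\sigma\in(0,\sigma_*]$, the curves $\Gamma_\eps$ converge locally uniformly to the upper half of $\partial(\sigma W)$ as $\eps\to0$.
\end{proposition}

\Proof
Let $r\in(0,(p_0-p_n)/4)$ be a constant to be chosen in Step 3, independently of $\sigma$. The constants $C$ below do not depend on $r$. Let $\theta_*$ be the least $\theta\in J$ with $\beta(\theta)\ge p_0-r$, and let $\theta_*=\pi/2$ if there is none. By \eqref{penalty} and $H(\pi/2)=h_W(\pi/2)=0$,
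\begin{align}
\label{contact}
H(\theta_*)\ge\sigma h_W(\theta_*).
\end{align}

{\it Step 1. If $\sigma$ is small in terms of $r$, then $\theta_*\to\theta_w$ as $\eps\to0$.}
Write $Z(\theta)=e^{i\theta}(\ell(\theta)+i\tilde H(\theta))$. Here $\ell\ge0$ because $Z(\theta)$ lies in the closed first quadrant. For $0<\delta\le\theta-\theta_w$, the definition of $\tilde H(\theta-\delta)$ gives
\begin{align}
\label{ell}
\ell(\theta)\sin\delta+\tilde H(\theta)\cos\delta\le\tilde H(\theta-\delta).
\end{align}
Suppose that $\theta_*\ge\theta_w+\delta$ for some $\delta>0$ along a sequence $\eps\to0$. By \eqref{penalty}, \eqref{HH} and \eqref{contact}, $\tilde H(\theta_*)=\sigma h_W(\theta_*)+o(1)$. Then \eqref{ell} and \eqref{hW} show that
$$
\ell(\theta_*)\sin\delta\le\sigma\big(h_W(\theta_*-\delta)-h_W(\theta_*)\cos\delta\big)+o(1)\le C\sigma\delta+o(1).
$$
Hence $|Z(\theta_*)|\le C_0\sigma$ for small $\eps$, with $C_0$ independent of $\delta$.

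For $p_0-r<p<p_0-r/2$, the segment $L_p$ ends either on the graph of $\beta$ at an angle at least $\theta_*$, or on the side $\theta=\pi/2$. So the end point of $z(L_p)$ does not lie beyond $Z(\theta_*)$ on the wall, and its modulus is at most $C_0\sigma$. By \eqref{zder} and Lemma \ref{uniform} (iii), the initial point has modulus at least some $\kappa_r>0$ independent of $\eps$ and $\sigma$. If $C_0\sigma<\kappa_r$, apply \eqref{lengtharea} with $\varrho=1/|z|$ on $\{C_0\sigma<|z|<\kappa_r\}$ and $\varrho=0$ elsewhere:
$$
\log2\,\Big(\log\frac{\kappa_r}{C_0\sigma}\Big)^2\le C\log\frac{\kappa_r}{C_0\sigma}.
$$
This is impossible for small $\sigma$.

{\it Step 2. A bound for $\psi$ near the nose.}
Let $\sigma$ be as in Step 1, and let $\eps\le\sigma$ be so small that $\theta_*<\pi/2$. Put
$$
D'=D\cap\{\theta>\theta_*,\ p<p_0-r\}.
$$
Since $\beta(\theta_*)\ge p_0-r$, $\psi$ vanishes on $\partial D'\cap\{p<p_0-r\}$. Eliminating $\varphi$ from \eqref{hod} gives
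$$
(kq\psi_p+l\psi_\theta)_p+(ka\psi_\theta-l\psi_p)_\theta=0.
$$
Use the variables $s=(p_0-p)/r\in(1,3)$ and $\theta$, and multiply by $r^{3/2}$. The coefficients become $kqr^{-1/2}$, $\pm lr^{1/2}$ and $kar^{3/2}$. By Lemma \ref{stagnation} they are bounded and elliptic, uniformly in $r$. Extend the coefficient matrix by the identity outside $D'$. Then $\tilde\psi=\psi{\bf 1}_{D'}$ is a nonnegative subsolution in $(1,3)\times\mathbb R$.

In this strip $F\ge C^{-1}r^{-3/2}\psi$ on $D'$, because $q(p,\Sigma(\cdot))$ is increasing on $[0,\infty)$. Hence, by \eqref{penalty},
$$
\int_{\mathbb R}\int_1^3\tilde\psi\,ds\,d\theta\le C\sqrt r\int_JH\,d\theta\le C\sigma\sqrt r.
$$
The local maximum estimate (\cite[Theorem 8.17]{GT}, which holds with the $L^1$ norm by the usual interpolation) gives $\tilde\psi\le C\sigma\sqrt r$ on $s=2$. Thus, with $\lambda=C_1\sigma\sqrt r$ and $C_1$ independent of $r$,
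\begin{align}
\label{barrier}
\psi\le\lambda(p-p_n)
\end{align}
on the boundary of $D''=D'\cap\{p<p_0-2r\}$.

We claim that \eqref{barrier} holds in $D''$ if $\sigma$ is small. Expanding \eqref{sedov} gives
$$
q\psi_{pp}+a\psi_{\theta\theta}=2b\psi_p-\Sigma'(\psi)\big(q_S\psi_p^2+a_S\psi_\theta^2\big).
$$
At an interior maximum of $\psi-\lambda(p-p_n)$, the left-hand side is nonpositive, while $\psi_p=\lambda$ and $\psi_\theta=0$. Now $|q_S|\le Cb$, and $|\Sigma'(\psi)|\le C$ by Lemmas \ref{uniform} (i) and \ref{regular}. So the right-hand side is at least $b\lambda(2-C\lambda)$, which is positive for small $\sigma$. This proves the claim.

{\it Step 3. Convergence of the support functions.}
Let $(\theta',\theta'')$ be a component of $\{\theta\in(\theta_*,\pi/2):H<\sigma h_W\}$. On it $\beta=p_n$ by \eqref{penalty}. At both end points $H=\sigma h_W$, by \eqref{contact} and $H(\pi/2)=0$. Average the last equation in \eqref{legendre} over $p\in(p_n,p_n+\delta)$. We have $G=0$ at $p_n$, and $G\le q_e\lambda\delta$ at $p_n+\delta$ by \eqref{barrier}. Letting $\delta\to0$, we obtain
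$$
\tilde H''+\tilde H\le q_eC_1\sigma\sqrt r\quad\mbox{in }(\theta',\theta'')
$$
in the sense of distributions.

Now fix $r$ so that $q_eC_1\sqrt r\le r_0$, and then fix $\sigma_*$ as required in Steps 1 and 2. By \eqref{hW} and \eqref{HH}, the function $Y=\sigma h_W-\tilde H$ satisfies $Y''+Y\ge0$ in $(\theta',\theta'')$ and $Y\le\delta_\eps$ at the end points. The interval is shorter than $\pi$, so comparison gives $Y\le\sqrt2\,\delta_\eps\cos(\theta-\pi/4)$ in it. At the points of $[\theta_*,\pi/2]$ outside these components, $Y\le\delta_\eps$ by \eqref{HH}. Together with \eqref{penalty} and Step 1, this proves that $\tilde H\to\sigma h_W$ locally uniformly in $(\theta_w,\pi/2]$.

{\it Step 4. Convergence of the curves.}
Parametrize $\Gamma_\eps$ by arc length. Any sequence of these curves has a locally uniformly convergent subsequence. The limit is a convex curve with inclination in $J$, and it starts at the origin by Lemma \ref{stagnation}. For each $\theta>\theta_w$, the points $Z(\theta)$ stay bounded by \eqref{ell}. So the limit has the support function $\sigma h_W$ on $(\theta_w,\pi/2]$.

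The closed convex set bounded by the limit and its mirror image contains the wedge $\{x\ge|y|\cot\theta_w\}$, and so does $\sigma W$. Their support functions are thus infinite outside the polar cone of this wedge, and they agree in its interior. Being convex and lower semicontinuous, they agree everywhere. Hence the two sets coincide.
\End

\subsection{Existence and properties of solutions}

We now prove the existence assertion in Theorem \ref{main1}, with $d_*=1/\sigma_*$, together with Theorem \ref{main2}. Fix $\sigma\le\sigma_*$ and let $\eps\to0$, passing to subsequences when necessary.

\smallskip
{\it The limit domain.}
By Lemmas \ref{regular} and \ref{uniform} (i), the functions $t$, $\Sigma$ and $X_s$ converge in $C^\infty_{\rm loc}$. The limits satisfy $X_s(0)=-1$, $X_s'(y)=t(my)$, $t'\ge0$, $t(0)=0$ and $t(+\infty)=t_e$. The walls converge by Proposition \ref{recovery}.

The gradient of $\psi$ in the physical plane has length $\rho q\le C$, while $\psi=my$ on the shock and $\psi=0$ on the wall. Hence a point of the shock with ordinate $y>0$ is at distance at least $y/C$ from the wall in the $\eta$-direction. So the limit shock does not meet $\sigma W$. The domain $\Omega$ between them is connected, and each of its compact subsets lies in $\Omega_\eps$ for small $\eps$.

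\smallskip
{\it The limit flow.}
The maps $\tau+i\theta$ take their values in a strip. By Lemma \ref{stagnation} and (Q2), they converge locally uniformly in $\Omega$. Near the shock the convergence is smooth up to the boundary, and $t$ is not constant. So the limit is a quasiconformal embedding of $\Omega$ into the strip.

On compact subsets of $\Omega$ we therefore have uniform H\"older bounds for $(p,\theta)$ and uniform positive lower bounds for $q$. The induction in Lemma \ref{regular} gives convergence of the flows in $C^\infty_{\rm loc}$. The limit belongs to $C^\infty(\Omega\cup\Gamma_{\rm sh})$ and satisfies \eqref{phy1}, \eqref{phy2}, $q>0$ and \eqref{range}.

Since $(p,\theta)$ is an open map, its bounds in Theorem \ref{main2} (ii) are strict. The limit at infinity in (iii) follows from \eqref{growth} and Lemma \ref{uniform} (i), which are uniform in $\eps$. By \eqref{range}, it implies $\liminf_{|z|\to\infty}q>0$.

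Near a point of the shock, the image of $(p,\theta)$ lies on one side of the polar. So the function $T_2$ in \eqref{T2} has one sign and is not identically zero. By the Hopf lemma, $\nabla T_2\ne0$ on the shock. Then $D(p,\theta)$ is invertible there, and $t'>0$. This proves (i), and it shows that $\Sigma'(\psi)<0$ for $\psi>0$.

By \eqref{euler}, the vorticity is
\begin{align}
\label{crocco}
v_x-u_y=-{\rm div}\frac{\nabla\psi}{\rho}=\frac{\rho^\gamma}{\gamma-1}\Sigma'(\psi).
\end{align}
In $\Omega\cap\{y>0\}$ we have $\psi\ge0$ and $\nabla\psi\ne0$, hence $\psi>0$. Thus the vorticity does not vanish there, and $S_e<S<S_n$.

\smallskip
{\it Behavior at the body.}
The limit $\psi$ is locally Lipschitz in $\overline\Omega$ and vanishes on $\partial(\sigma W)$. Combining \eqref{crocco} with $B=B_\infty$ gives
\begin{align}
\label{stream}
(c^2-u^2)\psi_{xx}-2uv\,\psi_{xy}+(c^2-v^2)\psi_{yy}
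=-\rho^{\gamma+1}\Big(q^2+\frac{c^2}{\gamma-1}\Big)\Sigma'(\psi).
\end{align}
Since $M\le M_e<1$, this is a uniformly elliptic equation in two variables with bounded coefficients and locally bounded right-hand side. Flatten the $C^2$ boundary, and combine the interior and boundary H\"older estimates for the gradient (\cite[Theorems 12.4 and 9.31]{GT}). It follows that $\nabla\psi$ is locally H\"older continuous up to the body, including the origin.

Now $|\nabla\psi|^2=(\rho q)^2$, and the derivative of $(\rho q)^2$ with respect to $p$ is $-2\rho(1-M^2)<0$. So $U$ is a smooth function of $(\nabla\psi,S)$. Hence $U$ is locally H\"older continuous in $\overline\Omega$, and \eqref{phy3} holds.

At the origin $\nabla\psi=0$, since $\psi$ vanishes both on the body and on the axis. The right-hand side of \eqref{stream} is locally bounded by a multiple of $|\psi|$, because $\Sigma'(0)=0$. So the Hopf lemma gives $\nabla\psi\ne0$ at all other points of the body. A dilation by the factor $d=1/\sigma$ finishes the proof.
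\End

\subsection{Nonexistence}

The first proposition completes the proof of Theorem \ref{main1}. It assumes neither symmetry of the flow nor convexity of the shock.

\begin{proposition}
If $\theta_w>\theta_d$, the problem \eqref{phy1}--\eqref{phy3} has no solution.
\end{proposition}

\Proof
Suppose that there is one. Choose $y_0$ so large that, in $\Omega'=\Omega\cap\{y>y_0\}$, the wall is straight and $\inf q>0$. This is a Jordan domain on the sphere. The function
$$
\Phi=e^{p+i(\theta-\theta_w)}
$$
is well defined and bounded in $\Omega'$, and it is quasiregular by \eqref{intrinsic} and Definition \ref{def}. On the wall $\im\Phi=0$. On the shock $|\theta|\le\theta_d$, so $\im\Phi\le-\delta$ for some $\delta>0$.

By the Stoilow factorization (\cite[$\S\,5.5$]{AIM}) and Carath\'eodory's theorem, $\Phi={\mathcal F}\circ\chi$, where $\chi$ is a homeomorphism of $\overline{\Omega'}\cup\{\infty\}$ onto the closed unit disc with $\chi(\infty)=1$, and $\mathcal F$ is bounded and holomorphic. Near $1$, the boundary values of $\im{\mathcal F}$ vanish on one side and are at most $-\delta$ on the other. The Schwarz integral formula then gives $|\re{\mathcal F}(s)|\to\infty$ as $s\to1^-$, a contradiction.
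\End

\begin{proposition}
\label{smalld}
Let $\theta_w\le\theta_d$. Any solution with the properties in Theorem \ref{main2} has $d\ge1/C$.
\end{proposition}

\Proof
Put $p_1=(p_n+p_0)/2$. Choose $r_1>0$ so that the upper wall has inclination at least $(\theta_w+\pi/2)/2$ in $\{|z|<r_1\}$, and suppose that $d<r_1$. For $d<r<r_1$, the upper half of the circle $|z|=r$ contains an arc in $\Omega$ from the shock to the wall. At its initial point $p\le p_n$ and $\theta\le\theta_w$. Follow the arc until it reaches either $\{p=p_1\}$ or the wall. The image of this part under $(p,\theta)$ has length at least
$$
\kappa=\min\{p_1-p_n,\ (\pi/2-\theta_w)/2\}.
$$
In $\Omega\cap\{y>0,\ p<p_1\}$, the map $(p,\theta)$ is injective, has distortion at most $C$ by \eqref{range} and \eqref{intrinsic}, and takes its values in $\mathcal R$. So its Dirichlet integral over this set is at most $C$. The Cauchy--Schwarz inequality on the arcs now gives $\kappa^2\log(r_1/d)\le C$.
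\End

\end{document}
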